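\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\area}{area}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\e{\varepsilon}

\begin{document}

\title{Independence of Ceresa cycles in an isogeny class}
\author{Claude}
\date{Autonomous unpublished manuscript}
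\subjclass{14C25, 14C34, 14G40, 14H40}
\keywords{Ceresa cycle, Torelli theorem, isogeny, Griffiths group, Beilinson--Bloch height}

\begin{abstract}
We prove that the Ceresa cycles of distinct complex curves with isogenous polarized Jacobians are linearly independent, provided the curves have no non-trivial self-correspondences of small degree. The bound on the degree does not depend on the genus. Independence persists in the Griffiths group when the Jacobians are Hodge generic. This gives a Torelli theorem up to isogeny, valid for all curves of large gonality whose Jacobians have endomorphism ring $\Z$. The proof shows that the cycles are almost orthogonal for the height pairing.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g\geq 2$, with Jacobian $J$. Choose a divisor class $e$ such that $(2g-2)e$ is canonical, and embed $C$ in $J$ by $\iota(x)=x-e$. The \emph{Ceresa cycle}
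\[
\kappa(C)=[\iota(C)]-[-1]_*[\iota(C)]\in\CH_1(J)
\]
is homologically trivial, so it also has a class in the Griffiths group $\Gr_1(J)$. Chow groups and Griffiths groups have rational coefficients throughout, and $\kappa(C)$ is then independent of $e$.

Ceresa proved that $\kappa(C)\neq0$ in $\Gr_1(J)$ for a very general curve of genus at least $3$ \cite{ceresa}. The cycle vanishes for hyperelliptic curves and for some others \cite{blls,beauville,lagashnidman,deng}; constraints on its vanishing locus are given in \cite{gaozhang,kerrtayou}. Lilienfeldt and Shnidman \cite{LS} found cyclic Fermat quotients whose Ceresa cycles have torsion Abel--Jacobi image. They observed that these curves admit correspondences with hyperelliptic curves, and asked whether a correspondence carries one Ceresa cycle to a multiple of the other.

Behind this lies a general question: which linear relations hold among the Ceresa cycles of curves with isogenous Jacobians? Nori found infinitely many independent Ceresa cycles on a very general abelian threefold \cite{nori}, and Shnidman and Sweeting did the same on the cubes of many elliptic curves over $\bar\Q$ \cite{SS}. Both arguments take place in genus $3$ and select suitable curves within the isogeny class. We show that there are no relations at all unless one of the curves has a non-trivial self-correspondence of small degree.

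\subsection{Independence}

A \emph{correspondence} between $C$ and $C'$ will mean an irreducible curve in $C\times C'$ which dominates both factors. Its \emph{degree} is the larger of the degrees of the two projections. Let $d(C)$ be the least degree of a correspondence between $C$ and itself, other than the diagonal. Call an isogeny from a Jacobian to a polarized abelian variety \emph{polarized} if it pulls the polarization back to a multiple of the canonical one.

\begin{theorem}\label{thm:main}
There is an absolute constant $d_0$ with the following property. Let $C_1,\dots,C_r$ be pairwise non-isomorphic complex curves of genus $g\ge2$ with $d(C_i)\geq d_0r^4$, and let $u_i\colon J(C_i)\to A$ be polarized isogenies to a polarized abelian variety. Then
\[
u_{1*}\kappa(C_1),\ \dots,\ u_{r*}\kappa(C_r)
\]
are linearly independent in $\CH_1(A)$. If the Mumford--Tate group of $A$ is $\GSp_{2g}$, they are linearly independent in $\Gr_1(A)$.
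\end{theorem}

If $\End(J)=\Z$, then $d(C)$ is at least half the gonality of $C$ (Lemma \ref{l:degrees}). So for fixed $r$ and large $g$, the condition on $d(C)$ holds on a dense Zariski open subset of the moduli space. Section \ref{s:example} gives examples with $r$ arbitrarily large. The case $r=2$ is a Torelli theorem up to isogeny.

\begin{corollary}\label{cor:torelli}
Let $C$ and $C'$ be curves of gonality at least $32d_0$ whose Jacobians have endomorphism ring $\Z$. If an isogeny $J(C)\to J(C')$ sends $\kappa(C)$ to a rational multiple of $\kappa(C')$, then $C\simeq C'$.
\end{corollary}

The rational Chow motive $\mathfrak h(C)$ only remembers the isogeny class of $J$. Together with its multiplication, it remembers much more.

\begin{corollary}\label{cor:motive}
Suppose that $d(C)$ and $d(C')$ are at least $16d_0$. If $\mathfrak h(C)\simeq\mathfrak h(C')$ as algebras in the category of rational Chow motives, then $C\simeq C'$.
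\end{corollary}

These results should be compared with the pointed Torelli theorem of Hain and Pulte \cite{hain,pulte}, which uses integral structures and so has the classical Torelli theorem at its disposal. For very general curves, see also \cite{BP,CP}. Our statements apply to individual curves, including those defined over $\bar\Q$.

\subsection{Heights}

After specialization we may work over $\bar\Q$. One-cycles on a polarized abelian variety then carry a symmetric height pairing $\langle\ ,\ \rangle$, recalled in Section \ref{s:pairing}. On $J$, the number $\langle C,C\rangle$ is the Beilinson--Bloch height of the Gross--Schoen cycle \cite{zhang10}. Let $\omega_C^2$ be the self-intersection of Zhang's admissible dualizing sheaf \cite{zhang93}, which is positive by Ullmo's theorem \cite{ullmo}. Theorem \ref{thm:main} follows by comparing two estimates.

\begin{theorem}\label{thm:heights}
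Let $C$ and $C'$ be curves of genus $g\geq4$ over $\bar\Q$, with canonically polarized Jacobians $(J,\theta)$ and $(J',\theta')$.
\begin{enumerate}
\item[(a)] Let $u\in\Hom(J,J')\otimes\Q$ satisfy $u^*\theta'=m\theta$ with $m>0$. If $1\le n\leq g$ and every correspondence between $C$ and $C'$ has degree at least $n$, then
\[
m^{-3/2}\,\bigl|\langle u_*C,C'\rangle\bigr|\leq 7\,\bigl(\omega_C^2\,\omega_{C'}^2/n\bigr)^{1/2}.
\]
\item[(b)] There are absolute constants $c_1,d_1>0$ such that $\langle C,C\rangle\geq c_1\,\omega_C^2$ whenever $d(C)\geq d_1$.
\end{enumerate}
\end{theorem}

Both parts come from one inequality. Let $H$ be the sum of the two dualizing sheaves on $C\times C'$, and let $P$ be the Poincar\'e bundle attached to $u$. In the absence of correspondences of small degree, $H+tP$ stays ample for large $|t|$; divisors of this shape go back to Vojta \cite{vojta}. We show that ampleness forces $(H+tP)^3\leq H^3$, and the coefficient of $t^3$ is the height pairing. For (b) we also perturb the metric of $P$.

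\subsection{Outline}

Section \ref{s:prelim} recalls the necessary Arakelov theory. Section \ref{s:volume} proves the inequality just mentioned and Theorem \ref{thm:heights}(a). Section \ref{s:local} constructs the perturbation and proves Theorem \ref{thm:heights}(b). In Section \ref{s:proofs} we deduce the main results, give examples, and indicate what remains open.

\section{Preliminaries}\label{s:prelim}

\subsection{Adelic line bundles}

We use integrable adelic $\Q$-line bundles on projective varieties over a number field $K$, written additively; see \cite{YZ} for these and for their Deligne pairings. Intersection numbers and sums over places are normalized to be invariant under extension of $K$, and we enlarge $K$ freely. A function $f$ on the analytic space at a place $v$ is identified with the trivial bundle with $\|1\|_v=e^{-f}$. Its curvature is $dd^cf$, where $dd^c=\frac i\pi\partial\bar\partial$ at infinite places. A real number denotes a trivial bundle of that arithmetic degree, with constant metrics. A subscript $1$ or $2$ denotes pullback from a factor of a product. We use the integration by parts formula of \cite{CLT} without comment.

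Let $X$ be a surface over $K$. Write $\vol$ and $\vol_\chi$ for the arithmetic volume and $\chi$-volume. Minkowski's theorem gives $\vol\geq\vol_\chi$. If $L_K$ is ample, adding a constant $c$ to $L$ adds $3cL_K^2$ to both $\vol_\chi(L)$ and $L^3$. We need two theorems. The first is Yuan's inequality \cite[Thm.\ 2.2]{yuan08}: for $N$ and $F$ nef,
\begin{equation}\label{eq:siu}
\vol_\chi(N-F)\geq N^3-3N^2F.
\end{equation}
The second is the isoperimetric inequality \cite{yuan09,chen}, a consequence of arithmetic Fujita approximation and the Hodge index theorem: for $H$ nef and $\vol(L)>0$,
\begin{equation}\label{eq:iso}
(L\cdot H^2)^3\geq\vol(L)\,(H^3)^2.
\end{equation}
Both pass from hermitian to adelic line bundles by uniform approximation.

\subsection{The height pairing}\label{s:pairing}

Let $A$ be an abelian variety over $K$ with a symmetric ample bundle $\theta$, rigidified and canonically metrized. On $A\times A$ put $P_A=\theta(x-y)-\theta_1-\theta_2$. This bundle is bilinear in $(x,y)$. For rational $\e>0$, both bundles
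\begin{equation}\label{eq:dom}
\e^{-1}\theta_1+\e\theta_2\pm P_A
\end{equation}
are semipositive, since they are positive multiples of pullbacks of $\theta$. For one-cycles $Z,Z'$ on $A$ define
\[
\langle Z,Z'\rangle=P_A^3\cdot(Z\times Z').
\]
This pairing is symmetric, and $\langle [n]_*Z,Z'\rangle=n^3\langle Z,Z'\rangle$. In particular $\langle u_*Z,Z'\rangle$ makes sense for a rational homomorphism $u$.

\begin{lemma}\label{l:pairing}
The pairing factors through $\CH_1(A)$. Suppose that $A$ has dimension $g\geq3$ and Mumford--Tate group $\GSp_{2g}$, and let $u\colon J(C)\to A$ be an isogeny. Then $\langle Z,u_*C\rangle=0$ for every algebraically trivial $Z$.
\end{lemma}

\begin{proof}
Let $W$ be a surface and $Y$ a curve, both mapping to $A$. By \eqref{eq:dom}, at each place the measure $c_1(P_A)^3$ on $W\times Y$ is bounded in absolute value by $c_1(\e^{-1}\theta_1+\e\theta_2)^3$. The latter has mass $O(\e^{-1})$, so the former is zero. Hence $\langle\operatorname{div}\phi,Y\rangle=\sum_v\int\log|\phi|_v\,c_1(P_A)^3=0$ for every rational function $\phi$ on $W$.

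Now let $W\subset B\times A$ be a flat family of curves over a smooth projective curve $B$. Let $N$ be the Deligne pairing of three copies of $P_A$ along $W\times C\to B$. Its height at $b$ is $\langle W_b,u_*C\rangle$, and its curvature vanishes at every place by the above. It suffices to show that $N_K$ is torsion, because then the height is constant.

The class of $N_K$ is the image of $u_*C$ under a map $\CH_1(A)\to\CH_0(B)$ which is induced by an algebraic cycle and is odd under $[-1]$. Thus $2N_K$ is the image of the Abel--Jacobi invariant of $\kappa(C)$ under a morphism of Hodge structures $H_3(J)(-1)\to H_1(B)$. This morphism kills the primitive part of $H_3(J)$, which is irreducible of level $3$. Since $(2g-2)e$ is canonical, the Abel--Jacobi invariant of $\kappa(C)$ is primitive up to torsion \cite{pulte}.
\end{proof}

\subsection{Admissible metrics}

Let $C/K$ have split semistable reduction. Let $\omega$ on $C$ and $\Delta=\mathcal O(\Delta)$ on $C\times C$ carry their admissible metrics \cite{zhang93}, so that $\Delta|_\Delta=-\omega$. The bundle $\omega$ is nef. Put $\xi=\omega/(2g-2)$; its curvature at $v$ is the canonical probability measure $\mu=\mu_v$. With $P=(\iota\times\iota)^*P_J$, we have \cite{zhang10}, \cite[Thm.\ 2.10]{yuan21}
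\begin{equation}\label{eq:theta}
\iota^*\theta=g\xi-\tfrac12\xi^2,\qquad P=\Delta-\xi_1-\xi_2+\xi^2,\qquad P|_\Delta=-2\iota^*\theta.
\end{equation}

For $u$ as in Theorem \ref{thm:heights}(a), put $P_u=(u\iota\times\iota')^*P_{J'}$ on $C\times C'$. Then $P_u^3=\langle u_*C,C'\rangle$, and the underlying bundle has self-intersection $-2gm$. Here $\xi_2$ and $\omega_2$ are pulled back from $C'$. For $j,k\in\{1,2\}$ we have
\begin{equation}\label{eq:Pu}
c_1(P_u)c_1(\xi_j)=0,\qquad P_u\,\xi_j\,\xi_k=0,\qquad P_u^2\,\omega_1=-m\,\frac{2g-1}{2g-2}\,\omega_C^2,
\end{equation}
and symmetrically for $P_u^2\omega_2$. The first identity follows from \eqref{eq:dom} as above. For the others, take the Deligne pairings of $P_{J'}$ with $\xi_2$ and with itself along $J'\times C'\to J'$. Their underlying classes are $0$ and $-2\theta'$, and $[2]^*$ multiplies them by $2$ and $4$. So they equal $0$ and $-2\theta'$ with their canonical metrics, and \eqref{eq:theta} applies.

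Zhang's invariant is $\varphi=\sum_v\varphi_v$, where $\varphi_v=\int\log\|1\|_{\Delta,v}\,c_1(P)^2$. Expanding one factor of $P^3$ by \eqref{eq:theta} gives his formula \cite{zhang10}
\begin{equation}\label{eq:zhang}
\langle C,C\rangle=P^3=\frac{2g+1}{2g-2}\,\omega^2-\varphi.
\end{equation}

\section{A cubic inequality}\label{s:volume}

\subsection{Bundles that are semipositive along a fibration}

Say that an adelic line bundle $L$ on $C\times C'$ is \emph{semipositive over $C$} if, at every place $v$, it becomes semipositive after adding the pullback of some semipositive metric $M_v$ on a positive multiple of the canonical bundle of $C$. No bound on $M_v$ is imposed.

\begin{proposition}\label{p:cubic}
Let $H$ be a nef bundle on $C\times C'$ with $H^3>0$. Let $L$ be semipositive over $C$, with $L_K$ ample and $L\cdot H^2=H^3$. Then $L^3\leq H^3$.
\end{proposition}

\begin{proof}
The point is that \eqref{eq:siu} loses nothing when $F$ is pulled back from a bundle of self-intersection zero on $C$.

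Since $L_K$ is ample, $L$ is semipositive outside a finite set $S$ of places, which we take to contain the infinite ones. We may assume that the $M_v$ for $v\in S$ are metrics on one ample bundle $M$. Fix $\e>0$. We claim that, after extending $K$, there are $n$ and $s_0,s_1\in H^0(C,nM)$ such that
\[
\psi_v=-\tfrac1n\log\max(\|s_0\|_v,\|s_1\|_v)\quad\text{satisfies}\quad|\psi_v|<\e\qquad(v\in S).
\]
This condition is open in $(s_0,s_1)$ and is preserved by taking powers. By weak approximation it suffices to treat one place, over a finite extension of $K_v$.

At a finite place, approximate $M_v$ by an ample model. A power of this model is globally generated. As the special fibre is a curve, two sections generate it once the residue field is large enough.

At an infinite place, approximate a power of $M_v$ by the metric for which $\max_i\|t_i\|=1$, where $t_0,\dots,t_N$ are generating sections. The image of $C$ under $(t_0^k:\dots:t_N^k)$ has degree $O(k)$. By Lelong's inequality it is covered by $O(k\delta^{-2})$ balls of radius $\delta$. Two random linear forms of norm $1$ are both smaller than $\delta$ somewhere on a given ball with probability $O(\delta^4)$. Taking $\delta$ to be a small multiple of $k^{-1/2}$ gives two combinations of the $t_i^k$ with $k^{-1/2}\ll\max(\|s_0\|,\|s_1\|)\ll1$. For large $k$ the claim follows.

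Let $F$ be $1/n$ times the pullback by $(s_0:s_1)$ of $\mathcal O(1)$ with the metrics defining the Weil height. Then $F$ is nef, $F^2=0$, and $F+\psi_v=M_v$ at $v\in S$. Put $L'=L+\sum_{v\in S}(\psi_v)_1$. The bundle $L'+F_1$ is semipositive at every place and is ample on the generic fibre, so $L'+F_1+c$ is nef for a large constant $c$. Every intersection number containing $F_1^2$ vanishes. Hence \eqref{eq:siu} gives $\vol_\chi(L'+c)\geq(L'+c)^3$, and therefore
\[
\vol(L')\geq\vol_\chi(L')\geq L'^3.
\]
If $L'^3>0$, then \eqref{eq:iso} gives $L'^3(H^3)^2\leq(L'H^2)^3$. The total variation of $dd^c\psi_v$ is at most $2\deg M$, so $L'^3=L^3+O(\e)$ and $L'H^2=H^3+O(\e)$. Let $\e\to0$.
\end{proof}

\subsection{Almost orthogonality}

\begin{lemma}\label{l:ample}
Let $u$ be as in Theorem \ref{thm:heights}(a), with $g\geq4$. Let $a>0$ and $t$ be rational with $t^2m\leq g$, and put $L=a\omega_1+a^{-1}\omega_2+tP_u$. Then $L_K^2>0$, and $L_K$ has positive degree on the fibres of the projections and on every correspondence of degree at least $t^2m$.
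\end{lemma}

\begin{proof}
We have $L_K^2=8(g-1)^2-2gt^2m>0$, and $P_u$ has degree zero on fibres. Let $D$ be a correspondence with projections of degrees $n_1,n_2$, and let $n=\max(n_1,n_2)\geq t^2m$. Adjunction and Riemann--Hurwitz give $D^2\geq-(2g-2)n_1n_2/n$. By the Hodge index theorem on the orthogonal complement of the two fibre classes,
\[
(t\deg P_u|_D)^2\leq2gt^2m\,(2n_1n_2-D^2)\leq2gt^2m\,(2+2g/n)\,n_1n_2\leq8g^2n_1n_2.
\]
The degree of $a\omega_1+a^{-1}\omega_2$ on $D$ is at least $4(g-1)\sqrt{n_1n_2}$, and $16(g-1)^2>8g^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:heights}(a)]
Let $H=a\omega_1+a^{-1}\omega_2$ and $L=H+tP_u$, with $t^2m\leq n$. Then $L_K$ is ample by Lemma \ref{l:ample}, $L$ is semipositive over $C$ by \eqref{eq:dom}, and $LH^2=H^3>0$ by \eqref{eq:Pu}. Proposition \ref{p:cubic} gives $3t^2P_u^2H+t^3P_u^3\leq0$. Using both signs of $t$, we obtain
\[
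|t|\,|P_u^3|\leq\tfrac72\,m\,\bigl(a\,\omega_C^2+a^{-1}\omega_{C'}^2\bigr).
\]
Let $t^2$ tend to $n/m$ and $a^2$ to $\omega_{C'}^2/\omega_C^2$.
\end{proof}

\section{Perturbing the metric}\label{s:local}

For $C'=C$, the same argument only shows that $P^3\geq-O(\omega^2/\sqrt{d(C)})$. A positive lower bound comes from the following local statement, in which the intersection numbers are the local ones at $v$.

\begin{proposition}\label{p:local}
There is an absolute integer $B\geq1$ with the following property. For $g\geq4$ and every place $v$, there is an integrable function $f=f_v$ on the analytification of $C\times C$, zero at places of good reduction, such that:
\begin{enumerate}
\item[(i)] $\int f\,d\mu\,d\mu=0$, and $2\xi_2-f$ is semipositive over $C$;
\item[(ii)] $f\cdot P^2\leq-\varphi_v/2$;
\item[(iii)] the numbers $g\,|f^2\xi_1|$, $g\,|f^2\xi_2|$, $|f^2P|$ and $|f^3|$ are at most $B\varphi_v$.
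\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:heights}(b), assuming Proposition \ref{p:local}]
Put $s=1/(8B)$, $t=36/s$, and $d_1=t^2$. A map $C\to\PP^1$ of least degree shows that $d(C)\leq g$, so $g\geq d_1$. Let
\[
H=\omega_1+\omega_2,\qquad Q=P+s\sum\nolimits_vf_v,\qquad L=H-tQ.
\]
The degree of $L$ on the diagonal is $4g-4+2gt>0$, so $L_K$ is ample by Lemma \ref{l:ample}. Since $2ts+1\leq2g-2$, property (i) and \eqref{eq:dom} show that $L$ is semipositive over $C$. Also $QH^2=0$. Proposition \ref{p:cubic} therefore gives $Q^3\geq3Q^2H/t$. By \eqref{eq:Pu}, (ii) and (iii),
\[
Q^3\leq P^3-\tfrac32s\varphi+4Bs^2\varphi=P^3-s\varphi,\qquad Q^2H\geq-3\omega^2-\tfrac12s\varphi.
\]
Hence $P^3\geq s\varphi/2-s\omega^2/4$. By \eqref{eq:zhang} we have $\varphi\geq\omega^2-P^3$, and so $P^3\geq s\omega^2/6$.
\end{proof}

We now prove Proposition \ref{p:local}, dropping $v$ from the notation.

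\subsection{Finite places}

Let $\mathcal C$ be the minimal regular model. Let $\Gamma$ be its reduction graph, $\delta$ the total length of $\Gamma$, and $K_\Gamma\geq0$ its canonical divisor, viewed as a measure. The Green function of the diagonal is $i+G$, where $i$ is the intersection multiplicity on minimal regular models and $G$ is the Green function of $\mu$ on $\Gamma$ \cite{zhang93}. We take $f=G$.

Write $\Delta=D+G$. Then $D$ is the model divisor given by the diagonal section in Knudsen's stabilization of the first projection $\mathcal C\times\mathcal C\to\mathcal C$ \cite{knudsen}. This section is a Cartier divisor whose normal bundle is $-\omega_{\mathcal C}$. Since $\omega_{\mathcal C}$ is semipositive, so is $D+(\omega_{\mathcal C})_1$. Up to a constant, $2\xi_2-G=D+(\xi_2-P)-\xi_1$, so (i) follows from \eqref{eq:dom}.

The function $i$ has integral zero against $c_1(Y)c_1(Y')$ for all $Y,Y'\in\{D,G,\xi_1,\xi_2\}$; compare \cite[\S3]{zhang10}. Indeed, $c_1(D)^2$ is supported at the generic points of the special fibre, where $i=0$. If $Y$ is pulled back from a factor, integrate along the fibres: there $c_1(Y')$ is supported on the graph, where again $i=0$. Finally, $G(x,y)=G(x,x)$ on the open set $\{i>0\}$, so the case $Y=G$ reduces to the previous one because curvature measures are local \cite{CLD}.

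It follows that $GP^2=-\varphi$, which gives (ii). It also follows that
\[
G^2Y=\int G\,c_1(\Delta)c_1(Y)-\int_CG(x,x)\,c_1(Y|_\Delta)
\]
for $Y$ in the span of these four bundles. Put $\rho=\int G(x,x)\,d\mu$, and let $E\geq0$ be the Dirichlet energy of $x\mapsto G(x,x)$. Taking $Y=\xi_j$, $P$ and $G$ in turn gives
\[
G^2\xi_j=-\rho,\qquad G^2P=2g\rho-\varphi,\qquad G^3=(2g-2)\rho-\varphi+E.
\]
Since $G|_\Delta=\omega_{\mathcal C}-\omega$, we have $E=(2g-2)\rho-\int G(x,x)\,dK_\Gamma$. As $G(x,x)\geq0$, this gives $0\leq E\leq(2g-2)\rho$. Zhang's formula for $\varphi$ \cite[Thm.\ 1.3.1]{zhang10} reads
\[
4\varphi+\delta=\int G(x,x)\,\bigl((10g+2)\,d\mu-dK_\Gamma\bigr)=(8g+4)\rho+E,
\]
and Cinkir proved that $\delta\leq39\varphi$ \cite{cinkir}. So $g\rho$ is at most an absolute multiple of $\varphi$, and (iii) follows.

\subsection{Infinite places}

Now $C$ is a Riemann surface, and all implied constants are absolute. For a $(1,0)$-form $\alpha$ write $|\alpha|^2=\frac i2\alpha\wedge\bar\alpha$. Let $\alpha_1,\dots,\alpha_g$ be an orthonormal basis of holomorphic forms, and put $m_{jk}=\frac i2\alpha_j\wedge\bar\alpha_k$. Then $g\mu=\sum|\alpha_j|^2$, and we set
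\[
\beta=g(\mu_1+\mu_2)+c_1(P)=\sum_j|\alpha_j(x)-\alpha_j(y)|^2,\qquad \nu=-c_1(P)^2=2\sum_{j,k}m_{jk}(x)\overline{m_{jk}(y)}.
\]
We have $\pm c_1(P)\leq g(\mu_1+\mu_2)$ and $0\leq\nu\leq2g^2\mu_1\mu_2$. The Green function $G=-\log\|1\|_\Delta$ satisfies $dd^c_yG=\mu-\delta_x$ and $\int G\,d\mu(y)=0$, and $\varphi=\int G\,d\nu$.

\begin{lemma}\label{l:hersch}
We have $\varphi\geq(g-1)/2$.
\end{lemma}

\begin{proof}
We use test functions in the manner of Hersch \cite{hersch}. The functions $\pi_{jk}=m_{jk}/(g\mu)$ are the entries of the rank one projector attached to the canonical map. The total energy $-\sum\int\bar\pi_{jk}\,dd^c\pi_{jk}$ is twice the degree of that map, namely $4(g-1)$. We have $\sum\int\bar\pi_{jk}(m_{jk}-\delta_{jk}\mu)=g-1$. Since $G$ inverts $-dd^c$, the Cauchy--Schwarz inequality gives $(g-1)^2\leq4(g-1)\cdot\varphi/2$.
\end{proof}

Rescale the hyperbolic metric in the collars of the short closed geodesics \cite[Ch.\ 4]{buser}. This gives a conformal metric, with area form $dA$, for which $C$ is the union of a part of area $O(g)$ and at most $3g-3$ flat cylinders $[0,\ell]\times\R/2\pi\Z$. Any annulus in $C$ with the same core as such a cylinder is conformal to a cylinder of length at most $\ell+O(1)$, as one sees on the annular cover. The metric has uniformly bounded geometry. So we may fix a cover, with bounded overlap, by holomorphic charts $z_j$ of a fixed radius in which the metric is uniformly comparable to the Euclidean one. We also fix a partition of unity $\chi_j$ with bounded derivatives, supported on smaller discs. By the mean value inequality, $g\mu$ and its derivatives are bounded in these charts.

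\begin{lemma}\label{l:gradient}
The derivatives of $G$ of any fixed positive order are bounded away from any fixed neighborhood of the diagonal. Those of $G(x,y)+\log|z_j(x)-z_j(y)|$ are bounded near it. If $\eta$ is a real harmonic form with integer periods, then $|\eta|\ll\int\eta\wedge*\eta$ everywhere.
\end{lemma}

\begin{proof}
Let $T$ be the truncation of $G(x,\cdot)$ to an interval of length $\lambda$. Then $\int dT\wedge d^cT=T(x)-\int T\,d\mu\leq\lambda$. On a coordinate disc, Sobolev's inequality in $L^4$ then shows that $G(x,\cdot)$ differs from its median by more than $\lambda$ on a set of area $O(\lambda^{-2})$. So it is within $O(1)$ of a constant in $L^1$. The bounds follow from interior elliptic estimates and the symmetry of $G$.

For $\eta\neq0$, each level set of its primitive $C\to\R/\Z$ carries total flux $\int\eta\wedge*\eta$. So the same argument applies to a local primitive divided by this number.
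\end{proof}

Let $\sigma$ be a smooth radial probability measure on $\{|z|<\delta_0\}$, and let $\lambda_0\geq0$ be the compactly supported solution of $dd^c\lambda_0=\sigma-\delta_{z=0}$. Define
\[
\Lambda(x,y)=\sum_j\chi_j(x)\,\lambda_0\bigl(z_j(y)-z_j(x)\bigr),\qquad f=G-\Lambda+\int\Lambda\,d\mu\,d\mu.
\]
Then $f$ is smooth and $dd^c_yf\leq\mu$. Since $\mu$ is strictly positive, (i) holds. We have $\int\Lambda\,d\nu\ll\delta_0^2g$. By Lemma \ref{l:hersch} we can fix an absolute $\delta_0$ for which $\varphi/2\leq\int f\,d\nu\ll\varphi$, and this gives (ii). By Lemma \ref{l:gradient}, the first and second derivatives of $f$ are bounded.

It remains to prove (iii). We have $\beta|_\Delta=0$ and $c_1(\Delta)\wedge\beta=2g\mu_1\mu_2-\nu$. Integration by parts gives
\begin{equation}\label{eq:sos}
\int df\wedge d^cf\wedge\beta=\int f\,d\nu+\int\Lambda\,dd^cf\wedge\beta\ll\varphi+g\ll\varphi.
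\end{equation}
Fix $y$, and write $\partial_yf=f_y\,dw$ and $\alpha_j(y)=a_j\,dw$, where $dw$ has length one at $y$. Up to a constant factor, the left side of \eqref{eq:sos} is $\int I(y)\,dA(y)$, where
\[
I(y)=\sum_j\bigl\|f_y\,\alpha_j+a_j\,\partial_xf\bigr\|^2
\]
and the $L^2$ norms are taken in the variable $x$. This does not depend on the orthonormal basis. The form $\partial_xf$ is orthogonal to holomorphic forms. So for every holomorphic $\alpha$ of norm one,
\begin{equation}\label{eq:tests}
I(y)\geq\Bigl|\int f_y\,|\alpha|^2\Bigr|^2,\qquad\text{and}\qquad I(y)\geq\|f_y\,\alpha\|^2\ \text{ if }\alpha(y)=0.
\end{equation}
The next lemma is an archimedean counterpart of Cinkir's inequality.

\begin{lemma}\label{l:area}
We have $\area(C)\ll\varphi$.
\end{lemma}

Grant this for the moment. Choosing the basis so that $a_2=\dots=a_g=0$, we find that $\int|f_y|^2\,g\mu(x)\leq I(y)+O(1)$. The same holds with $x$ and $y$ exchanged. Hence
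\[
\int df\wedge d^cf\wedge g(\mu_1+\mu_2)\ll\varphi+\area(C)\ll\varphi.
\]
Since $f^2Y=-\int df\wedge d^cf\wedge c_1(Y)$, this bounds $g|f^2\xi_j|$ and $|f^2P|$. Off the support of $\Lambda$ we have $\pm dd^cf=\pm c_1(\Delta)\leq(g+1)(\mu_1+\mu_2)$. The support of $\Lambda$ has volume $O(\area(C))$. So $|f^3|\ll\varphi$ too, which proves (iii).

\subsection{Long cylinders}

\begin{proof}[Proof of Lemma \ref{l:area}]
Let $R$ be a large absolute constant. By Lemma \ref{l:hersch}, we need only bound the total length of the cylinders with $\ell\geq R^2$. By \eqref{eq:sos}, it suffices to show that $I(y)\gg1$ on a fixed proportion of each of them.

Fix such a cylinder, with coordinates $(t,\vartheta)$ and circles $S_t$. Let $\eta$ be the harmonic form Poincar\'e dual to its core, and write $\int\eta\wedge*\eta=2\pi k$. If $k\neq0$, let $\alpha_0$ be the multiple of $\eta^{1,0}$ of norm one. Expand holomorphic forms in Fourier series on the cylinder. The constant term of $\alpha_0$ has mass $k$ per unit length, so $k\ell\leq1$. Forms orthogonal to $\alpha_0$ have no constant term. The remaining terms contribute $O(e^{-R})$ to $g\mu$ on the part at distance at least $R$ from the ends.

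Take $y\in S_t$ with $2R\leq t\leq\ell-2R$, and let $N$ be the part of the cylinder within distance $R$ of $S_t$. Then $g\mu(N)\ll1/R$. Let $p(x)=\partial_tf(x,y)=2\operatorname{Re}f_y$, and let $U_t(x)$ be the average of $\partial_tG(x,\cdot)$ over $S_t$. The function $U_t$ has $\mu$-mean zero and jumps by $1$ across $S_t$, and $dU_t=\pm\eta$ off $S_t$. For $x\notin N$, Lemma \ref{l:gradient} and Fourier expansion on $N$ give $p(x)=U_t(x)+O(1/R)$. Both functions are bounded on $N$. Thus
\begin{equation}\label{eq:pU}
\|(p-U_t)\alpha\|\ll R^{-1/2}\|\alpha\|\qquad\text{for every holomorphic }\alpha.
\end{equation}
We distinguish three cases.

\smallskip
\emph{Case 1: the core separates.} Then $U_t$ is constant on each side of $S_t$. Let $C^+$ be a side of $\mu$-mass at most $1/2$. Cap it off with a disc. The resulting surface has positive genus, so it has a holomorphic form of norm one. This form is exact on the cylinder and is $O(e^{-R})$ near $S_t$. Cutting off its primitive there gives a closed form $a$ on $C$, supported on $C^+$, with $\|a^{0,1}\|=O(e^{-R})$. An exact form has $(1,0)$ and $(0,1)$ parts of equal norm, so $a$ is within $O(e^{-R})$ of a holomorphic form. We obtain $\alpha$ of norm one with mass at least $3/4$ on $C^+$. Then $|\int U_t|\alpha|^2|\geq1/4$, and $I(y)\gg1$ by \eqref{eq:tests} and \eqref{eq:pU}.

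\smallskip
\emph{Case 2: $k\ell\geq1/32$.} Put $q(t)=\int U_t|\alpha_0|^2$. If $V$ is the part of the cylinder between $S_t$ and $S_{t+\ell/3}$, then $U_t-U_{t+\ell/3}=1_V-\mu(V)$. So, when both circles are at distance at least $2R$ from the ends,
\[
q(t)-q(t+\ell/3)\geq(1-1/g)\,k\ell/3-O(e^{-R})\geq1/200.
\]
Hence $|q(t)|\geq1/400$ for a fixed proportion of the $t$, and we conclude as before.

\smallskip
\emph{Case 3: $0<k\ell<1/32$.} By Lemma \ref{l:gradient}, $\eta=\pm k(dt+O(e^{-R}))$ on $N$. So the leaf of $\eta$ through $y$ is a circle $S$ close to $S_t$. Cut $C$ along $S$. On the cut surface, the primitive $U$ of $\pm\eta$ which agrees with $U_t$ outside $N$ has constant boundary values $b$ and $b-1$. After changing sign if necessary, we may assume $b\geq1/2$. Put
\[
\Omega=\{U>b-1/8\},\qquad\Omega'=\{U>b-1/16\},
\]
moving the levels slightly so that they are regular. Note that $U\geq1/3$ on $\Omega$.

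By the maximum principle, both sets are connected and $H_1(\Omega')\to H_1(\Omega)$ is injective. If $\Omega'$ were an annulus, it would be a cylinder of length about $1/(16k)>2\ell$, which is impossible. So $H_1(\Omega',\R)$ contains a plane $W$ through the class of $S$. The intersection form vanishes on $W$, because $S$ is a boundary component.

For $\gamma\in W$, let $a_\gamma$ be the form of least norm in the $L^2$ closure of the closed compactly supported forms on $\Omega$ dual to $\gamma$. It is harmonic on $\Omega$, it is non-zero if $\gamma\neq0$, and $\int_\gamma*a_\gamma=\|a_\gamma\|^2$. Extend it by zero, and let $\Pi a_\gamma$ be its harmonic projection on $C$. We claim that
\begin{equation}\label{eq:proj}
\|\Pi a_\gamma\|\gg\|a_\gamma\|.
\end{equation}

By the coarea formula, there is a regular level $\lambda$ between those defining $\Omega$ and $\Omega'$ with $\int_{U=\lambda}|a_\gamma|^2|\eta|^{-1}ds\ll\|a_\gamma\|^2$. On this level curve, write the restriction of $*a_\gamma$ as $\phi\cdot*\eta$. Extend $\phi$ to almost all of $\{U<\lambda\}$ by making it constant on the gradient lines of $U$. Let $\zeta$ be $*a_\gamma$ above level $\lambda$ and $\phi\cdot*\eta$ below it. Then $\zeta$ is weakly closed on the cut surface. The measure $*\eta$ on level curves is preserved along gradient lines, so $\|\zeta\|\ll\|a_\gamma\|$.

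On annuli of unit length on either side of $S$, we have $\zeta=c\,d\vartheta+d\psi$ with the same constant $c$. By Poincar\'e's inequality we can cut off $\psi$ near $S$, obtaining a closed form $\zeta'$ on $C$ with $\|\zeta'\|\ll\|a_\gamma\|$ and the same period on $\gamma$. Then
\[
\|a_\gamma\|^2=\int_\gamma\zeta'=\int_C\Pi a_\gamma\wedge\zeta'\ll\|\Pi a_\gamma\|\,\|a_\gamma\|,
\]
which proves \eqref{eq:proj}.

The estimate extends to $\gamma\in W\otimes\C$. Put $\alpha_\gamma=(\Pi a_\gamma)^{1,0}$. As $W$ is isotropic, the two Hodge components of $\Pi a_\gamma$ have equal norm, so $\|\alpha_\gamma\|\gg\|a_\gamma\|$. Since $\|\alpha_\gamma\|^2$ is the inner product of $\alpha_\gamma$ with $a_\gamma$, which is supported on $\Omega$, a fixed proportion of the mass of $\alpha_\gamma$ lies in $\Omega$. Because $W$ has dimension two, we can choose $\gamma\neq0$ with $\alpha_\gamma(y)=0$. Then $\|U_t\alpha_\gamma\|\gg\|\alpha_\gamma\|$, and $I(y)\gg1$ by \eqref{eq:pU} and the second inequality in \eqref{eq:tests}.
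\end{proof}

This completes the proofs of Proposition \ref{p:local} and Theorem \ref{thm:heights}.

\section{Curves with isogenous Jacobians}\label{s:proofs}

\subsection{Proofs of the main results}

\begin{lemma}\label{l:degrees}
If $C$ and $C'$ are non-isomorphic curves of the same genus $g\geq2$, then every correspondence between them has degree at least $\sqrt{d(C)}$. If $\End(J)=\Z$, the gonality of $C$ is at most $2d(C)$.
\end{lemma}

\begin{proof}
Let $D\subset C\times C'$ have degree $n$. Its projection to $C'$ is not birational, since a non-constant map $C'\to C$ would be an isomorphism. So the pairs $x\neq x'$ related by $D$ to a common point of $C'$ form a curve, whose components are correspondences of degree at most $n^2$.

Now suppose $\End(J)=\Z$, and let $D\subset C\times C$ be a non-diagonal correspondence of degree $n$. It acts on $J$ as an integer $k$. With the notation of Lemma \ref{l:ample}, $2gk^2=2n_1n_2-D^2\leq2gn^2$, so $|k|\leq n$. The class of $D(x)-kx$ is independent of $x$. If $k\leq0$, these divisors are effective and move. If $k>0$, then $D(x)+kx'$ and $D(x')+kx$ are distinct and linearly equivalent for general $x,x'$. In both cases $C$ has a pencil of degree at most $2n$.
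\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose an integer $d_0\geq\max(4,d_1,(7/c_1)^4)$ and put $d=d_0r^4$, so that $g\geq d$. Suppose that there is a non-trivial relation. Spread out the curves, the isogenies and the relation over an integral variety over $\bar\Q$. Curves of bounded degree form a bounded family, so the conditions $d(C_i)\geq d$ and $C_i\not\simeq C_j$ are constructible. They therefore hold on a dense open set. Specialize to a $\bar\Q$-point of this set. For the statement about $\Gr_1(A)$, we may choose the point so that the Mumford--Tate group is still $\GSp_{2g}$ \cite[\S5]{andre}.

Write $u_i^*\theta=m_i\theta_i$, where $\theta_i$ is now the canonical polarization of $J(C_i)$. Consider the symmetric matrix with entries
\[
M_{ij}=\frac{\langle u_{i*}C_i,u_{j*}C_j\rangle}{(m_im_j)^{3/2}\,(\omega_{C_i}^2\omega_{C_j}^2)^{1/2}}.
\]
Theorem \ref{thm:heights}(b) gives $M_{ii}\geq c_1$. For $i\neq j$, apply Theorem \ref{thm:heights}(a) to $u_j^{-1}u_i$, taking $n=\sqrt d$ by Lemma \ref{l:degrees}. This gives $|M_{ij}|\leq7d^{-1/4}\leq c_1/r$. So $M$ is positive definite. Since $\langle u_{i*}\kappa(C_i),Z\rangle=2\langle u_{i*}C_i,Z\rangle$, Lemma \ref{l:pairing} turns the relation into a non-zero vector in the kernel of $M$. This is a contradiction.
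\end{proof}

Corollary \ref{cor:torelli} follows from Lemma \ref{l:degrees}, as every isogeny is polarized when the endomorphism ring is $\Z$.

\begin{proof}[Proof of Corollary \ref{cor:motive}]
An isomorphism of algebras respects the trace maps up to a non-zero scalar. Up to such scalars it therefore respects the diagonal in $C^2$, the small diagonal in $C^3$, and the canonical class. So it respects the Chow--K\"unneth decompositions defined by $e$. On $\mathfrak h^1$ it is given by a rational multiple of a polarized isogeny $u$. The $(\mathfrak h^1)^{\otimes3}$-component of the small diagonal is the Gross--Schoen cycle. Its image in $J$ under the sum map has the same component as $6[C]$ in the eigenspace where $[n]_*=n^3$, because $3^3-3\cdot2^3+3=6$. So these components of $u_*C$ and $C'$ are proportional. The height pairing depends only on these components, and the preceding proof with $r=2$ shows that $C\simeq C'$.
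\end{proof}

\subsection{Examples}\label{s:example}

We use Sunada's construction \cite{sunada}. Fix $k\geq1$ and a prime power $q$, and put $N=q^3+q^2+q+1$. Let $Y$ be a very general curve of large genus, so that $d(Y)$ is large by Lemma \ref{l:degrees}. Choose a connected \'etale Galois cover of $Y$ with group $\PGL_4(\F_q)^k$. In each factor choose the stabilizer of either a point or a plane in $\PP^3(\F_q)$. The quotients by the $2^k$ resulting subgroups are curves $C_i$ of degree $N^k$ over $Y$.

On functions of sum zero, the point--plane incidence matrix is $q$ times an isometry. So the $2^k$ permutation representations are isometric over $\Q$, and the $J(C_i)$ are related by polarized isogenies. The components of $C_i\times_YC_j$, other than the diagonal when $i=j$, have degree at least $q^2$. Any other correspondence maps onto a non-diagonal correspondence on $Y$, and so has degree at least $d(Y)/N^k$. Thus, for $q$ large and then $Y$ of large genus, Theorem \ref{thm:main} applies with $r=2^k$. These curves have isomorphic Chow motives, and their algebra structures distinguish them.

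\subsection{Future directions}

Theorem \ref{thm:main} says nothing about curves with automorphisms, since these have $d(C)=1$. In particular, it does not address the Fermat quotients of \cite{LS} themselves. We have also not computed $d_0$.

The method does give more than we have used. Theorem \ref{thm:heights}(a) places no condition on $d(C)$, and the proof of (b) only needs $g\geq d_1$ and the ampleness of $\omega_1+\omega_2-tP$ for one absolute value of $t$. If two curves have these properties and a polarized isogeny makes their Ceresa cycles proportional, then they are joined by a correspondence of absolutely bounded degree. It would be interesting to know whether they must be isomorphic, and whether the isogenies in Theorem \ref{thm:main} need to be polarized.

\end{document}
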